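\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm,dsfont}
\usepackage[margin=2.7cm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\ind}{\mathds{1}}
\newcommand{\im}{\mathrm{i}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\hH}{\widehat H}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\phi}{\varphi}
\renewcommand{\labelenumi}{(\alph{enumi})}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Derivation of the time dependent Gross-Pitaevskii equation for attractive and unstable interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}
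\maketitle

\begin{abstract}
We derive the three-dimensional time-dependent Gross-Pitaevskii equation from the dynamics of $N$ bosons without assuming that the many-body Hamiltonian is stable. The interaction is even, bounded and compactly supported. We require only that two particles have neither a bound state nor a zero energy resonance, and that three bosons have no bound state of energy exactly zero. The scattering length may be negative, in which case we obtain the focusing equation up to its blow-up time. The initial state may be any condensate with bounded kinetic energy per particle. This extends a theorem of Jeblick and Pickl, who treated a repulsive core with a weak attractive tail.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper is about the dynamics of a Bose-Einstein condensate in the Gross-Pitaevskii regime when the interaction has an attractive part. Jeblick and Pickl \cite{JP} treated potentials whose attractive part is weak enough for the many-body Hamiltonian to be stable. We show that stability is not needed.

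The state of $N$ bosons is a normalized vector $\Psi_t$ in $L^2_s(\R^{3N})$, the space of square integrable functions which are symmetric in $x_1,\dots,x_N\in\R^3$. It evolves by
\begin{equation}\label{schroe}
\im\partial_t\Psi_t=H_t\Psi_t,\qquad H_t=T+\sum_{i<j}V_N(x_i-x_j)+\sum_{j=1}^NA_t(x_j),
\end{equation}
where $T=-\sum_j\Delta_j$, $V_N(x)=N^2V(Nx)$, and $A_t$ is a bounded external potential. Let $\gamma^{(k)}_\Psi=\operatorname{Tr}_{k+1,\dots,N}|\Psi\rangle\langle\Psi|$ be the reduced density matrices. Assuming $\gamma^{(1)}_{\Psi_0}\to|\phi_0\rangle\langle\phi_0|$ as $N\to\infty$, we want to prove $\gamma^{(1)}_{\Psi_t}\to|\phi_t\rangle\langle\phi_t|$, where
\begin{equation}\label{GP}
\im\partial_t\phi_t=(-\Delta+A_t)\phi_t+8\pi a|\phi_t|^2\phi_t
\end{equation}
and $a$ is the scattering length of $\frac12V$.

For $V\ge0$ this was first achieved by Erd\H{o}s, Schlein and Yau \cite{ESY1,ESY2}. Rates of convergence and a norm approximation followed in \cite{BOS,Pickl15,BS,BK,COS}. For attractive interactions in three dimensions there are results for the softer potentials $N^{3\beta-1}V(N^\beta x)$ with $\beta<1/2$, see \cite{Pickl10,Chong}; the Gross-Pitaevskii regime is $\beta=1$. More is known in lower dimensions, see \cite{NN,BDN,Reichmann} and the references there.

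To our knowledge, \cite{JP} is the only derivation of \eqref{GP} from \eqref{schroe} in which $V$ takes negative values. There $V$ is radial, has a repulsive core, changes sign once, and has a small negative part. By an argument of Yin \cite{Yin} (see also \cite{Lee}), these hypotheses give, for some $\epsilon>0$ and all large $N$,
\begin{equation}\label{stab}
T+\sum_{i<j}V_N(x_i-x_j)\ \ge\ \epsilon\Big(T+\sum_{i<j}|V_N(x_i-x_j)|\Big).
\end{equation}
This excludes bound states of any number of particles, and it forces $a\ge0$ \cite{Seiringer}.

For the ground state energy of the dilute gas, the absence of many-body bound states is a necessary hypothesis \cite{LY}. For the dynamics it is not. Our hypotheses concern two and three particles only. They allow purely attractive $V$, for which the ground state energy of $H_t$ is of order $-N^4$. The condensate survives because bound clusters do not form in times of order one. To prove this, we add to $H_t$ a penalty which makes it stable. We then show that in any state of energy $O(N)$ of the new Hamiltonian, the probability that some four particles meet is $O(N^{-17/4})$. The square of the penalty is only slightly larger than $N^4$, so the two evolutions agree in norm as $N\to\infty$.

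\section{Main Result}

Constants $C,c>0$ do not depend on $N$ and may change from line to line. All estimates are meant for large $N$, and $O(N^{-\infty})$ means $O(N^{-n})$ for every $n$. We write $x_{ij}=x_i-x_j$, $X=(x_1,\dots,x_N)$, and $B[\Psi]=\langle\Psi,B\Psi\rangle$. The symbol $\ind$ denotes an indicator function or a spectral projection.

\begin{definition}
Let $\X=\{y\in(\R^3)^3:y_1+y_2+y_3=0\}\cong\R^6$, with the Euclidean norm of $\R^9$. The three-body Hamiltonian in the center of mass frame is
\[
h_3=-\Delta+\sum_{1\le i<j\le3}V(y_i-y_j)\qquad\text{on }L^2(\X).
\]
\end{definition}

\begin{assumption}\label{ass}
The potential $V\in L^\infty(\R^3,\R)$ is even and vanishes for $|x|\ge R$. Moreover:
\begin{enumerate}
\item $-(1-\epsilon)\Delta+\frac12V\ge0$ on $L^2(\R^3)$ for some $0<\epsilon<1$.
\item The equation $h_3\psi=0$ has no permutation symmetric solution $0\ne\psi\in H^2(\X)$.
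\end{enumerate}
\end{assumption}

Part (a) says that two particles have no bound state and no zero energy resonance. By the Lax-Milgram lemma it gives a unique $\omega\in\dot H^1(\R^3)$ with $-2\Delta\omega=V(1-\omega)$. The function $\omega$ is real and even, and it is the Newton potential of a compactly supported $L^6$ function. Hence
\begin{equation}\label{omega}
|\omega(x)|\le C(1+|x|)^{-1},\qquad|\nabla\omega(x)|\le C(1+|x|)^{-2}.
\end{equation}
The scattering length is defined by $8\pi a=\int V(1-\omega)$. This number is the minimum of $\int(2|\nabla f|^2+V|1-f|^2)$ over $f\in\dot H^1$. In particular $a<0$ whenever $V\ne0$ and $\int V\le0$.

Part (b) allows three-body bound states of negative energy, and it holds generically.

\begin{proposition}\label{generic}
Let $V$ be real, even, bounded and compactly supported, and let
\[
\lambda_*=\sup\{\lambda\ge0:-\Delta+\tfrac\lambda2V\ge0\}\in(0,\infty].
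\]
Then $\lambda V$ satisfies Assumption \ref{ass} for every $\lambda\in[0,\frac23\lambda_*)$. It also does so for every $\lambda\in[0,\lambda_*)$ outside a set which has no accumulation point in $[0,\lambda_*)$.
\end{proposition}

The proof is in Section \ref{sec3body}. Our main result is the following.

\begin{theorem}\label{theo}
Let $V$ satisfy Assumption \ref{ass}. Let $A$ be real, with $A,\dot A\in L^\infty([0,t_*]\times\R^3)$ for some $0<t_*<\infty$. Let $\phi\in C([0,t_*],H^1(\R^3))$ solve \eqref{GP} with $\|\phi_0\|=1$. Let $\Psi_t$ solve \eqref{schroe} with normalized initial data $\Psi_0\in L_s^2\cap H^1$ such that
\[
\lim_{N\to\infty}\operatorname{Tr}\big|\gamma^{(1)}_{\Psi_0}-|\phi_0\rangle\langle\phi_0|\big|=0,\qquad\sup_N\|\nabla_1\Psi_0\|<\infty .
\]
\begin{enumerate}
\item Then, uniformly in $t\in[0,t_*]$,
\begin{equation}\label{converge}
\lim_{N\to\infty}\operatorname{Tr}\big|\gamma^{(1)}_{\Psi_t}-|\phi_t\rangle\langle\phi_t|\big|=0 .
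\end{equation}
\item Suppose that the hypotheses hold for every $t_*$. Suppose also that \eqref{stab} holds, that $H_0[\Psi_0]\le CN$, and that $\int_0^\infty(\|\phi_s\|_\infty+\|\dot A_s\|_\infty)\,ds<\infty$. Then \eqref{converge} is uniform in $t\ge0$.
\end{enumerate}
\end{theorem}

\begin{remark}
\begin{enumerate}
\item The theorem contains both parts of the main theorem of \cite{JP}. Indeed, sending all but two or three particles to infinity in \eqref{stab} gives Assumption \ref{ass}(a) and $h_3\ge-\epsilon\Delta$. Moreover, \eqref{stab} and the convergence of the energy assumed in \cite{JP} bound $\|\nabla_1\Psi_0\|$. We do not need this convergence, so $\Psi_0=\phi_0^{\otimes N}$ is allowed. Nor do we need radial symmetry, $H^2$ regularity, or the decay of $\nabla\phi_s$ which is assumed in \cite{JP} for uniformity in time.
\item For $a<0$, solutions of \eqref{GP} can blow up. Part (a) applies to every $t_*$ below the blow-up time, with no smallness condition on $\phi_0$.
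\item At a two-body resonance $a$ is infinite and \eqref{GP} has no meaning. We leave two other cases open. The first is that of two-body bound states, where zero lies in the interior of the essential spectrum of $h_3$. The second is the failure of Assumption \ref{ass}(b). There, formal power counting suggests that atoms are converted into zero energy trimers at a rate of order one. We therefore expect \eqref{GP} to fail in general in that case, but we do not prove this.
\item The proof uses compactness and gives no rate. For the potentials of \cite{JP}, the method used there gives a power of $N$ under quantitative hypotheses on $\Psi_0$.
\end{enumerate}
\end{remark}

\section{Proof of Theorem \ref{theo}}

We first give a criterion, Lemma \ref{criterion}, under which an approximate solution of \eqref{schroe} follows \eqref{GP}. Then we construct such approximate solutions from a stable Hamiltonian $\hH_t$.

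Several ingredients are taken from earlier work. Correcting an observable by the scattering solution is an idea of \cite{Pickl15}, see also \cite{BK}. The use of de Finetti measures for uniqueness follows \cite{CHPS,ALR}. Energy cutoffs of the initial state appear in \cite{ESY1,ESY2}. Comparison with a truncated evolution is used for focusing gases in \cite{NN,BDN}, where the truncation is in the number of excitations. Our weighted estimates are of Agmon type \cite{Agmon}. Their combination with Hardy's inequality is known from the study of few-body thresholds \cite{BBV}.

\begin{definition}
\begin{enumerate}
\item Let $p_1^\phi=|\phi\rangle\langle\phi|$ act on $x_1$, and let $q_1^\phi=1-p_1^\phi$. A sequence of symmetric vectors $\Phi$ \emph{condenses in} $\phi$ if $\|q_1^\phi\Phi\|\to0$. If $\|\Phi\|\to1$, this is equivalent to $\gamma_\Phi^{(k)}\to|\phi^{\otimes k}\rangle\langle\phi^{\otimes k}|$ in trace norm, for one or for all $k$.
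\item For $I\subset\{1,\dots,N\}$ with center of mass $\bar x_I$, set
\[
y_I=N(x_i-\bar x_I)_{i\in I},\qquad\varrho_I=\frac{|y_I|}N=\min_{z\in\R^3}\Big(\sum_{i\in I}|x_i-z|^2\Big)^{1/2}.
\]
The size $\varrho_I$ increases with $I$ and is $1$-Lipschitz in $(x_i)_{i\in I}$. Let $n_k(r)$ be the number of sets $I$ with $|I|=k$ and $\varrho_I\le r$.
\item Let $w\ge0$ be smooth, radial and supported in $|x|\le1$, with $\int w=1$. Let $\tilde w$ be the indicator of $|x|\le\sqrt2$, normalized to integral one. With $w_r=r^{-3}w(\cdot/r)$, and likewise for $\tilde w$, set
\[
Y_r=N^{-2}\sum_{i\ne j}w_r(x_{ij}),\qquad\tilde Y_r=N^{-2}\sum_{i\ne j}\tilde w_r(x_{ij})=\mathrm{const}\cdot N^{-2}r^{-3}n_2(r).
\]
\item We fix
\[
\eta=\tfrac1{100},\qquad L=N^{-1+\eta},\qquad\ell=N^{-1/2}\ln^2N,\qquad M=8+\sup_{t\le t_*}\|\phi_t\|_4^4 .
\]
\end{enumerate}
\end{definition}

For fixed $r$ we have $|\nabla_jY_r|\le C_r/N$, so $|\nabla Y_r|\le C_rN^{-1/2}$, and $|\Delta Y_r|\le C_r$. Suppose that $\|\Phi\|\to1$ and $\Phi$ condenses in $\phi_t$. Then $Y_r$ converges in mean square to $\langle|\phi_t|^2,w_r*|\phi_t|^2\rangle\le M-8$, and therefore
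\begin{equation}\label{lln}
\|\ind(Y_r\ge M-7)\Phi\|\to0 .
\end{equation}

\begin{lemma}\label{free}
Fix $\kappa\ge1$ and $s\in\{3,4\}$. With suprema over all normalized symmetric $\Psi$ such that $T[\Psi]\le\kappa N$,
\[
\lim_{N\to\infty}\sup_\Psi\|\ind(n_3(4\ell)\ge N^\eta)\Psi\|=0,\qquad
\lim_{r\to0}\limsup_{N\to\infty}\sup_\Psi\|\ind(|\tilde Y_{s\ell}-Y_r|\ge1)\Psi\|=0 .
\]
If moreover $\Psi=\ind(T\le\kappa N)\Psi$, then for $0<\delta\le1$ and $r>0$
\begin{equation}\label{triples}
n_3(r)[\Psi]\le C_{\kappa,\delta}N^3r^{6-\delta}.
\end{equation}
\end{lemma}

\begin{proof}
Since $\|\ind(T>\kappa'N)\Psi\|^2\le\kappa/\kappa'$, it suffices to treat $\Psi=\ind(T\le\kappa N)\Psi$ for arbitrary $\kappa$. Let $S_j=1-\Delta_j$. Expanding $(N+T)^4$ and using symmetry gives $(S_1S_2S_3S_4)[\Psi]\le C_\kappa$.

Fix the total momentum $k$ of the first three particles. For $\tau>2$, Young's inequality gives
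\[
\iint\big(\langle k_1\rangle\langle k_2\rangle\langle k-k_1-k_2\rangle\big)^{-\tau}dk_1dk_2\le\|\langle\cdot\rangle^{-\tau}\|_{3/2}^3<\infty .
\]
By the inequalities of H\"older and Hausdorff-Young, the form $S_1S_2S_3$ therefore controls the squared $L^q$ norm in $(x_{13},x_{23})$ for every $2<q<\infty$, uniformly in $k$. So $\ind(\varrho_{\{1,2,3\}}\le r)\le C_\delta r^{6-\delta}S_1S_2S_3$. This proves \eqref{triples}. Markov's inequality with $\delta=\eta$ gives the first limit.

Similarly, $\sup_k\int\langle k_1\rangle^{-3/2}\langle k-k_1\rangle^{-2}dk_1<\infty$. Hence the restriction of a function $\Phi$ to $x_{12}=z$ is a bounded and $\frac14$-H\"older function of $z$ with values in $L^2$, with constant $C(S_1S_2)[\Phi]^{1/2}$. The function $D=\tilde w_{s\ell}-w_r$ has integral zero, so
\[
|D(x_{12})|\le CS_1S_2,\qquad\pm D(x_{12})\le Cr^{1/4}S_1S_2 .
\]
Also $|D|\le C\ell^{-3}$, and $|D(x_{13})|\le C\|D\|_{3/2}S_3\le C\ell^{-1}S_3$ by Sobolev's inequality. Sorting terms by the number of distinct indices, we find
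\[
\|(\tilde Y_{s\ell}-Y_r)\Psi\|^2\le C_\kappa\big(r^{1/2}+N^{-1}\ell^{-1}+N^{-2}\ell^{-3}\big).
\]
This gives the second limit.
\end{proof}

\begin{lemma}\label{criterion}
Let $[t_0,t_1]\subset[0,t_*]$. Let $\Phi_t\in L^2_s\cap H^2$ be Lipschitz in $t$ with values in $L^2$, with $\|\Phi_t\|\le1$. Assume that, uniformly on $[t_0,t_1]$,
\begin{gather}
\|\Phi_t\|\to1,\qquad\|(\im\partial_t-H_t)\Phi_t\|\to0,\label{c1}\\
\|\nabla_1\Phi_t\|\le C,\label{c2}\\
\|\ind(|x_{12}|\le b/N)\Phi_t\|\le C_bN^{-3/2}\quad\text{for every fixed }b\ge1,\label{c3}\\
\|\ind(\tilde Y_{3\ell}\ge3M)\Phi_t\|\to0.\label{c4}
\end{gather}
If $\Phi_{t_0}$ condenses in $\phi_{t_0}$, then $\Phi_t$ condenses in $\phi_t$, uniformly on $[t_0,t_1]$.
\end{lemma}

Here and below, time derivatives are strong derivatives, taken for almost every $t$.

\begin{proof}
Fix $k$ and $\xi,\zeta\in C_c^\infty(\R^{3k})$, regarded as functions of the first $k$ particles. In this proof $i,i'\le k<j,j'$. Set $m(t)=\langle\Phi_t,|\xi\rangle\langle\zeta|\Phi_t\rangle$.

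Let $b\ge R+1$, and let $e_{ij}$ be the indicator of $|x_{ij}|\le4b/N$. We use the same notation for other pairs of indices. By \eqref{c3}, $\|e_{ij}\Phi_t\|\le C_bN^{-3/2}$. Integration over $x_i$ gives $\|e_{ij}\,\xi\otimes\Theta\|\le C_bN^{-3/2}\|\Theta\|$ for every $\Theta$. Both bounds also hold for $e_{ii'}$. Only $O(N)$ interaction terms involve the first $k$ particles, and each is bounded by $CN^2$. Therefore \eqref{c3} alone implies
\begin{equation}\label{lip}
\big|\big\langle\Phi_t,[H_t,|\xi\rangle\langle\zeta|]\Phi_t\big\rangle\big|\le C .
\end{equation}
With \eqref{c1} we get $|\dot m|\le C$.

\emph{Step 1: the scattering length.} Let $\omega_b=\omega\chi(\cdot/b)$, where $\chi$ is smooth and radial, equals $1$ for $|x|\le1$ and vanishes for $|x|\ge2$. Put $\nu_b=2\Delta\omega_b+V(1-\omega_b)$. By \eqref{omega},
\[
|\nu_b|\le Cb^{-3}\ind(|x|\le2b),\qquad\int\nu_b=8\pi a .
\]
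Define $\omega_{ij}=\omega_b(Nx_{ij})$ and $F=1-\sum_{i,j}\omega_{ij}$. Let $\Theta_\xi=\langle\xi|F\Phi_t$ be the partial scalar product. It is a symmetric function of the last $N-k$ particles. The operators $\langle\xi|(F-1)$ and $\langle\xi|(\nabla_jF)$ have norm at most $C_bN^{-1/2}$. Hence $m=\langle\Theta_\xi,\Theta_\zeta\rangle+o(1)$, and for large $N$
\[
\|\Theta_\xi\|+\|\nabla_j\Theta_\xi\|\le C,\qquad\|e_{jj'}\Theta_\xi\|\le C_bN^{-3/2},
\]
with $C$ independent of $b$.

Let $H'$ be the part of $H_t$ which involves only the last $N-k$ particles. Define $\mathcal D$ by $\mathcal D(\xi\otimes\Theta)=H_tF(\xi\otimes\Theta)-F(\xi\otimes H'\Theta)$. By \eqref{c1} and the symmetry of $H'$,
\[
\im\partial_t\langle\Theta_\xi,\Theta_\zeta\rangle=\langle\mathcal D(\zeta\otimes\Theta_\xi),\Phi_t\rangle-\langle\Phi_t,\mathcal D(\xi\otimes\Theta_\zeta)\rangle+o(1).
\]
The product rule gives
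\begin{align*}
\mathcal D={}&F\sum_i\big(-\Delta_i+A_t(x_i)\big)+\sum_{i,j}N^2\nu_b(Nx_{ij})\\
&+F\sum_{i<i'}V_N(x_{ii'})+2\sum_{i,j}(\nabla_i\omega_{ij})\cdot(\nabla_i-\nabla_j)-\sum_{(i,j)\ne(i',j')}V_N(x_{ij})\,\omega_{i'j'} .
\end{align*}
For $(i,j)\ne(i',j')$ we have $\|\ind(|x_{ij}|\le R/N)\,\omega_{i'j'}\,\xi\otimes\Theta_\zeta\|\le C_bN^{-3}$. If $i\ne i'$, this follows by integrating over $x_i$ and $x_{i'}$. If $i=i'$, we insert $e_{jj'}$ and integrate over $x_i$. Likewise $\|e_{ii'}F\,\xi\otimes\Theta_\zeta\|\le C_bN^{-3/2}$. So the three terms in the second line contribute at most $C_b$ times
\[
N^2N^{-3},\qquad N\cdot N\cdot N^{-3},\qquad N^2\cdot N^2\cdot N^{-3/2}N^{-3}
\]
to $\langle\Phi_t,\mathcal D(\xi\otimes\Theta_\zeta)\rangle$. All three tend to zero.

\emph{Step 2: smoothing.} Fix $r>0$. The function $N^3\nu_b(N\cdot)-8\pi aw_r$ has integral zero. Write it as $\operatorname{div}E$, where $E$ is its Coulomb field. Then $|E(x)|\le C(|x|+b/N)^{-2}$, and $|E(x)|\le Cr|x|^{-3}$ for $|x|\ge2r$. Thus $\|E\|_2^2\le CN/b$ and $\|E\|_{6/5}^2\le Cr$. We expand the square below and integrate over $x_i$. The terms $j\ne j'$ contain a convolution of two copies of $|E|$, evaluated at $x_{jj'}$, whose $L^{3/2}$ norm is at most $\|E\|_{6/5}^2$. By Sobolev's inequality,
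\[
\Big\|\frac1N\sum_jE(x_{ij})\,\xi\otimes\Theta_\zeta\Big\|^2\le\frac CN\|E\|_2^2+C\|E\|_{6/5}^2\|\nabla_N\Theta_\zeta\|^2\le C(b^{-1}+r).
\]
The same holds with $\nabla_i\xi$ in place of $\xi$. Integrating by parts in $x_i$ and using \eqref{c2}, we may therefore replace $N^2\nu_b(Nx_{ij})$ by $8\pi aN^{-1}w_r(x_{ij})$, at the cost $C(b^{-1}+r)^{1/2}$. After this we may replace $F$ by $1$ everywhere, at the cost $o(1)$.

\emph{Step 3: the limit.} Since $|\dot m|\le C$, every subsequence has a further subsequence along which all matrix elements of all $\gamma^{(k)}_{\Phi_t}$ converge, uniformly in $t$. By the weak quantum de Finetti theorem \cite[Theorem 2.2]{LNR}, the limits have the form $\int|u^{\otimes k}\rangle\langle u^{\otimes k}|\,d\mu_t(u)$. Here $\mu_t$ is a unique phase invariant Borel probability measure on the closed unit ball of $L^2(\R^3)$. By \eqref{c2} and Rellich's theorem, the convergence holds in trace norm once all variables are restricted to a bounded set.

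Restrict the sum defining $Y_r$ to particles in a fixed ball. The moments of this bounded random variable converge to those of the corresponding integral of $w_r(x-x')|u(x)|^2|u(x')|^2$ under $\mu_t$. Hence its law converges weakly. Letting the ball grow, we obtain
\[
\mu_t\big(\langle|u|^2,w_r*|u|^2\rangle>3M+1\big)\le\limsup_N\|\ind(Y_r>3M+1)\Phi_t\|^2 .
\]
The right side vanishes as $r\to0$, by \eqref{c4} and Lemma \ref{free}. By Fatou's lemma, $\mu_t$ is carried by the weakly compact set $\mathcal K=\{\|u\|\le1,\ \|u\|_4^4\le3M+1\}$.

We now integrate the result of Steps 1 and 2 in time. We let $N\to\infty$, then $b\to\infty$, then $r\to0$. With $h^u=\sum_{i\le k}(-\Delta_i+A_t(x_i)+8\pi a|u(x_i)|^2)$, this gives
\begin{align}
\im\partial_t\int\langle u^{\otimes k},\xi\rangle\langle\zeta,u^{\otimes k}\rangle\,d\mu_t
=\int\Big(&\langle u^{\otimes k},\xi\rangle\langle h^u\zeta,u^{\otimes k}\rangle\nonumber\\
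&-\langle u^{\otimes k},h^u\xi\rangle\langle\zeta,u^{\otimes k}\rangle\Big)d\mu_t .\label{liouville}
\end{align}

\emph{Step 4: uniqueness.} Choose an orthonormal basis of $L^2(\R^3)$ consisting of $C_c^\infty$ functions whose span is dense in $H^2$. Its coordinates identify $\mathcal K$ with a compact subset of $\R^{\mathbb N}$. Each coordinate of the vector field $-\im(-\Delta+A_t+8\pi a|u|^2)u$ is a bounded Borel function on $[t_0,t_1]\times\mathcal K$. By \eqref{liouville}, $\mu_t$ solves the continuity equation of this field when tested with phase invariant monomials. For the other monomials both sides vanish by phase invariance. By $C^1$ approximation, the equation holds for all smooth functions of finitely many coordinates. The curve $\mu_t$ is weakly continuous, since its moments are continuous.

We apply the superposition principle \cite[Theorem 7.1]{AT}. It states that such a curve of probability measures on $\R^{\mathbb N}$, for a Borel field with integrable coordinates, is the family of time marginals of a probability measure on integral curves of the field. Almost every such curve $u_t$ stays in $\mathcal K$ and solves \eqref{GP} in $H^{-2}$. Since $\Phi_{t_0}$ condenses, it starts at $e^{\im\alpha}\phi_{t_0}$ for some $\alpha\in\R$.

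Put $z_t=u_t-e^{\im\alpha}\phi_t$. Both solutions are bounded in $L^2\cap L^4$. On an interval of length $\tau$ starting at a zero of $z$, Duhamel's formula and the Strichartz estimates \cite[Theorem 2.3.3]{Cazenave} give
\[
\|z\|_{L^\infty L^2}+\|z\|_{L^{8/3}L^4}\le C\tau\|z\|_{L^\infty L^2}+C\tau^{1/4}\|z\|_{L^{8/3}L^4}.
\]
Hence $z=0$. So every limit of $\gamma^{(1)}_{\Phi_t}$ equals $|\phi_t\rangle\langle\phi_t|$. As $\{\phi_t\}$ is compact in $L^2$, we get $\langle\phi_t,\gamma^{(1)}_{\Phi_t}\phi_t\rangle\to1$ uniformly in $t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo}]
The operator $\hH_t$ is defined in Section \ref{secpos}. In Lemma \ref{cutdyn} we verify conditions \eqref{c1}--\eqref{c4} and prove part (a) for initial data in the range of $\ind(\hH_0\le K_0N)$. By Lemma \ref{data}, such data approximate $\Psi_0$ in norm. Part (a) follows by unitarity.

Under the hypotheses of part (b), $H_t[\Psi_t]/N$ and $\|A_t\|_\infty$ are bounded above uniformly in $t$. So \eqref{stab} gives $\|\nabla_1\Psi_t\|^2+N|V_N(x_{12})|[\Psi_t]\le C$. By part (a) and lower semicontinuity, $\|\phi_t\|_{H^1}\le C$. We have
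\[
\||V_N(x_{12})|^{1/2}p_1^{\phi_t}\|\le CN^{-1/2}\|\phi_t\|_\infty,\qquad\|\phi_t(x_1)\Psi_t\|\le C\|\phi_t\|_3\|\nabla_1\Psi_t\|\le C .
\]
Consequently
\[
\Big|\frac d{dt}\|q_1^{\phi_t}\Psi_t\|^2\Big|\le2\Big|\Big\langle\Psi_t,\big((N-1)V_N(x_{12})-8\pi a|\phi_t(x_1)|^2\big)p_1^{\phi_t}\Psi_t\Big\rangle\Big|\le C\|\phi_t\|_\infty .
\]
With part (a), $\limsup_N\sup_{t\ge0}\|q_1^{\phi_t}\Psi_t\|^2\le C\int_{t_*}^\infty\|\phi_s\|_\infty ds$ for every $t_*$. Now let $t_*\to\infty$.
\end{proof}

\subsection{The three-body problem}\label{sec3body}

We use a partition of unity indexed by the graphs $\Gamma$ on the set of particles. For $b\ge R+2$ let
\[
\theta(x)=\frac\pi2\min\Big\{1,\Big(2-\frac{\ln|x|}{\ln b}\Big)_+\Big\},\qquad\chi_\Gamma=\prod_{\{i,j\}\in\Gamma}\sin\theta(x_{ij})\prod_{\{i,j\}\notin\Gamma}\cos\theta(x_{ij}).
\]
Where $\chi_\Gamma\ne0$, edges have length at most $b^2$ and all other pairs have distance at least $b$. Moreover
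\begin{equation}\label{graph}
\sum_\Gamma\chi_\Gamma^2=1,\qquad\sum_\Gamma|\nabla\chi_\Gamma|^2=2\sum_{i<j}|\nabla\theta(x_{ij})|^2\le\frac5{\ln^2b}\sum_{i<j}\frac{\ind(|x_{ij}|\le b^2)}{|x_{ij}|^2}.
\end{equation}

The next lemma rests on two known facts: without two-body bound states or resonances, $h_3$ has finitely many negative eigenvalues, and its zero energy states are square integrable (see \cite{Yafaev,Gridnev,BBV}). We include their short proofs.

\begin{lemma}\label{three}
There are $\Lambda,\sigma>0$ and finite rank orthogonal projections $Q\le P$ on $L^2(\X)$, commuting with permutations, such that:
\begin{enumerate}
\item $h_3+\Lambda P\ge c(-\Delta)$.
\item $Q$ commutes with $h_3$, and $P=Q$ on symmetric functions.
\item The range of $P$ is spanned by functions bounded by $Ce^{-4\sigma|y|}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\psi$ vanish for $|y|\le D$, where $D\ge2b^2$. Then $\chi_\Gamma\psi=0$ unless $\Gamma$ has at most one edge. So $h_3[\chi_\Gamma\psi]\ge\epsilon\|\nabla(\chi_\Gamma\psi)\|^2$ by Assumption \ref{ass}(a). We also have $h_3[\chi_\Gamma\psi]\ge4\|\chi_\Gamma\psi/|y|\|^2$. For the empty graph this is Hardy's inequality in $\R^6$. For one edge it holds for large $D$, since then $\|\nabla(\chi_\Gamma\psi)\|\ge cb^{-2}\|\chi_\Gamma\psi\|$. By \eqref{graph} and Hardy's inequality in $\R^3$, the IMS localization error is at most $C(\ln b)^{-2}\|\nabla\psi\|^2$. Choosing first $b$ and then $D$ large, we get
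\begin{equation}\label{ext}
h_3[\psi]\ge\tfrac\epsilon2\|\nabla\psi\|^2,\qquad h_3[\psi]\ge3\|\psi/|y|\|^2 .
\end{equation}
A further localization in $|y|$ gives, for some $C_0$ and without any support condition,
\begin{equation}\label{garding}
h_3+C_0\ind(|y|\le2D)\ge\tfrac\epsilon2(-\Delta).
\end{equation}

By Hardy's inequality in $\R^3$, the form $h_3$ is bounded on $\dot H^1(\X)$, and \eqref{ext} and \eqref{garding} extend to this space. By \eqref{garding} and Rellich's theorem, the operator $\mathsf A$ representing the form on $\dot H^1$ has its essential spectrum in $[\epsilon/2,\infty)$.

Suppose $\mathsf A\psi=0$, and let $g=\min\{(|y|-D)_+,n\}$. Then \eqref{ext} gives
\[
3\|g\psi/|y|\|^2\le h_3[g\psi]=\||\nabla g|\psi\|^2 .
\]
Since $3g^2/|y|^2\ge4/3$ for $3D\le|y|\le D+n$, the integral of $|\psi|^2$ over this region is at most $3\int_{|y|\le3D}|\psi|^2$. Letting $n\to\infty$ shows $\psi\in L^2$, and then $\psi\in H^2$. By Assumption \ref{ass}(b), $\mathsf A$ has no kernel among symmetric functions.

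Let $Q$ project onto the symmetric part of the negative spectral subspace of $h_3$. The whole negative subspace is finite dimensional, because the form of $\mathsf A$ is negative definite on it. For a bounded potential, eigenfunctions below the essential spectrum obey pointwise exponential bounds \cite[Section C.3]{Simon}. This fixes $\sigma$.

Take $\Lambda>C_0+3\|V\|_\infty$. On symmetric functions in $\dot H^1$, the form $h_3+\Lambda Q$ is nonnegative and is represented by a finite rank perturbation of $\mathsf A$. If $\psi$ lies in its kernel, testing with the eigenfunctions in the range of $Q$ gives $Q\psi=0$, and so $\psi=0$. Hence this form is coercive.

Finally, take the spectral projection of the Neumann Laplacian of the ball $|y|\le2D$ for the interval $[0,4C_0/\epsilon]$. Let $Q'$ be its part in the orthogonal complement of the symmetric functions. On that complement $C_0\ind(|y|\le2D)\le C_0Q'+\frac\epsilon4(-\Delta)$. By \eqref{garding}, $P=Q+Q'$ has all the stated properties.
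\end{proof}

\begin{proof}[Proof of Proposition \ref{generic}]
Assumption \ref{ass}(a) holds for all $\lambda<\lambda_*$, and this is all that was used for \eqref{garding}. For the potential $\lambda V$ we have $\mathsf A=1+\lambda\mathsf V$ with a fixed bounded self-adjoint operator $\mathsf V$. So the spectrum of $\mathsf V$ below $-1/\lambda_*$ is discrete, and part (b) can fail only if $-1/\lambda$ belongs to it. Furthermore, $-\Delta$ on $\X$ is $\frac23$ times the sum of the three relative kinetic energies $-\frac12(\nabla_i-\nabla_j)^2$. Hence $h_3\ge(1-\frac{3\lambda}{2\lambda_*})(-\Delta)$, which gives part (b) for $\lambda<\frac23\lambda_*$.
\end{proof}

\subsection{Positivity of the modified Hamiltonian $\hH_t$}\label{secpos}

\begin{definition}
For $|I|=3$, let $P_I$ and $Q_I$ denote $P$ and $Q$ acting on $y_I$, with $\bar x_I$ and the other particles fixed. For $s=1,2,3,4$ let $\cB_s=\cB_s^1\cup\cB_s^2\cup\cB_s^3$, where
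\[
\cB^1_s=\{n_4(sL)\ge1\},\qquad\cB^2_s=\{n_3(s\ell)\ge N^\eta\},\qquad\cB^3_s=\{\tilde Y_{s\ell}\ge(4/s)^3M\}.
\]
Set $Z=\sum_{|I|\in\{2,3\}}e^{-\sigma|y_I|}$ and
\[
\hH_t=H_t+U+W,\qquad U=\Lambda N^2\sum_{|I|=3}P_I,\qquad W=\Lambda'N^2(1+Z)\ind_{\cB_2}.
\]
The constant $\Lambda'\ge2$ is chosen such that $\sum_{i<j}|V_N(x_{ij})|\le(\Lambda'/2-1)N^2Z$.
\end{definition}

The operator $U$ lifts the three-body bound states, and $W$ penalizes crowded configurations. By Lemma \ref{three}(c), $0\le U\le CN^2Z$. The $L$-neighborhood of $\cB_s^1$ lies in $\cB^1_{s+1}$. The $\ell$-neighborhoods of $\cB^2_s$ and $\cB^3_s$ lie in $\cB^2_{s+1}$ and $\cB^3_{s+1}$. Outside $\cB_1$, every particle has at most two others within distance $L/2$ and at most $CN^{\eta/2}$ others within distance $\ell/2$, and $n_2(\ell)\le CN^2\ell^3$.

We need the IMS formula in the presence of the nonlocal term $U$. Let $B$ be $T+U$ plus a bounded real potential, and let $g$ be real, bounded and Lipschitz. Then
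\begin{gather}
B[g\Psi]=\operatorname{Re}\langle g^2\Psi,B\Psi\rangle+\||\nabla g|\Psi\|^2+\mathcal R,\label{ims}\\
\mathcal R=-\frac{\Lambda N^2}2\sum_{|I|=3}\iint P(y_I,y_I')\,\big(g(X)-g(X')\big)^2\,\overline{\Psi(X)}\Psi(X')\,dy_I'\,dX .\label{rem}
\end{gather}
Here $X'$ is $X$ with $y_I$ replaced by $y_I'$. Since $|P(y,y')|\le Ce^{-4\sigma(|y|+|y'|)}$ and $2|\Psi(X)\Psi(X')|\le|\Psi(X)|^2+|\Psi(X')|^2$, we have
\begin{equation}\label{gamma}
|\mathcal R|\le C(\gamma^2Z)[\Psi]\quad\text{if}\quad|g(X)-g(X')|\le N^{-1}\gamma(X)e^{\sigma N|X-X'|}\ \text{ for all }X,X'.
\end{equation}
One can take for $\gamma$ a multiple of the Lipschitz constant of $g$. If $g=e^f+\mathrm{const}$, where $f$ has Lipschitz constant $\lambda\le\sigma N/2$, one can take $\gamma=C\lambda e^f$.

\begin{lemma}\label{hardy}
Let $\Psi\in H^1(\R^{3N})$ vanish on $\cB_1$, and let $1\le b\le N^{\eta/2}$. Then, with $C$ independent of $b$,
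\[
\sum_{i<j}\frac{\ind(|x_{ij}|\le b/N)}{|x_{ij}|^2}[\Psi]\le C(T+bN)[\Psi],\qquad N^2Z[\Psi]\le C(T+N)[\Psi].
\]
\end{lemma}

\begin{proof}
For $u\in H^1(\R^3)$ and $\rho\le\rho'$, the Sobolev-Poincar\'e inequality gives
\[
\rho^{-2}\int_{|x|\le\rho}|u|^2\le C\int_{|x|\le\rho'}|\nabla u|^2+\frac{C\rho}{\rho'^3}\int_{|x|\le\rho'}|u|^2 .
\]
Hardy's inequality gives $\int_{|x|\le\rho}|u|^2/|x|^2\le C\int_{|x|\le\rho}(|\nabla u|^2+\rho^{-2}|u|^2)$. Using the first inequality for the radii $(b/N,L/2)$ and then for $(L/2,\ell/2)$, we find
\[
\int_{|x|\le\frac bN}\frac{|u|^2}{|x|^2}\le C\int_{|x|\le\frac L2}|\nabla u|^2+\frac{Cb}{N^\eta}\int_{|x|\le\frac\ell2}|\nabla u|^2+\frac{Cb}{N\ell^3}\int_{|x|\le\frac\ell2}|u|^2 .
\]
Apply this in the variable $x_i$ with center $x_j$, and sum over $i\ne j$. The three counting bounds valid outside $\cB_1$ give the first claim.

It follows that $N^2n_2(\frac b{2N})[\Psi]\le Cb^3(T+N)[\Psi]$. Outside $\cB_1$ we have $n_3(\frac b{2N})\le n_2(\frac b{2N})$, since a pair lies in at most one such triple. Now sum over integers $b\le N^{\eta/2}$ with weights $e^{-\sigma b/2}$. The remaining part of $Z$ is $O(N^{-\infty})$. This gives the second claim.
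\end{proof}

Adding a constant to $A$ changes $\Psi_t$ and $\phi_t$ only by phases. We may therefore assume that $A$ is larger than any given constant.

\begin{lemma}\label{pos}
After adding a large constant to $A$, the following hold on all of $L^2(\R^{3N})$, for every $t\le t_*$ and every $J$ with $|J|=4$:
\begin{gather}
\hH_t\ge c(T+N^2Z)+N,\label{coercive}\\
\hH_t\ge12\,\varrho_J^{-2}.\label{sharp}
\end{gather}
\end{lemma}

Hardy's inequality in the nine variables $y_J$ gives $T\ge\frac{49}4\varrho_J^{-2}$. The point of \eqref{sharp} is that the interaction costs almost nothing of this constant.

\begin{proof}
Let $H^\circ=T+\sum_{i<j}V_N(x_{ij})+U$. First let $\Psi$ vanish on $\cB_1$. Fix a large $b$ and put $\Psi_\Gamma=\chi_\Gamma(NX)\Psi$. If $\Psi_\Gamma\ne0$, every component of $\Gamma$ has at most three vertices, and different components do not interact. Drop all $P_I$ for which $I$ is not a component. Assumption \ref{ass}(a) and Lemma \ref{three}(a) then give the first of the inequalities
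\[
H^\circ[\Psi_\Gamma]\ge c_0T[\Psi_\Gamma],\qquad H^\circ[\Psi_\Gamma]\ge\tfrac{49}4\varrho_J^{-2}[\Psi_\Gamma],
\]
with $c_0>0$ independent of $b$. For the empty graph, the second follows from $H^\circ[\Psi_\Gamma]\ge T[\Psi_\Gamma]$. For any other graph it follows from $T[\Psi_\Gamma]\ge\frac14b^{-4}N^2\|\Psi_\Gamma\|^2$, since $\varrho_J^{-2}\le L^{-2}\ll N^2$ outside $\cB_1$.

We sum \eqref{ims} over $\Gamma$. Suppose $X\notin\cB_1$ and $|y_I|,|y_I'|\le b/2$. Then the pairs inside $I$ have distance at most $b/N$ in both $X$ and $X'$. In both configurations all other particles are farther than $b^2/N$ from those in $I$. So $\chi_\Gamma(NX)=\chi_\Gamma(NX')$ for all $\Gamma$. In any case $\sum_\Gamma(\chi_\Gamma(NX)-\chi_\Gamma(NX'))^2\le2$. Hence the remainders \eqref{rem} add up to at most $Ce^{-\sigma b}N^2Z[\Psi]$.

By \eqref{graph} and Lemma \ref{hardy}, we can fix $b$ so large that the total localization error is at most $(\frac{c_0}{100}T+CN)[\Psi]$. As $\sum_\Gamma T[\Psi_\Gamma]\ge T[\Psi]$, we obtain $(H^\circ+CN)[\Psi]\ge0.99\,c_0T[\Psi]$. Using this to absorb the error in the second inequality gives the constant $0.99\cdot\frac{49}4>12.1$. With Lemma \ref{hardy}, the operator $B=H^\circ+\frac12W+CN$ thus satisfies
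\begin{equation}\label{pieces}
B[\Psi]\ge c(T+N^2Z)[\Psi],\qquad B[\Psi]\ge12.1\,\varrho_J^{-2}[\Psi].
\end{equation}
If instead $\Psi$ vanishes outside $\cB_2$, then $B[\Psi]\ge(T+N^2Z)[\Psi]$ by the choice of $\Lambda'$. So \eqref{pieces} holds in this case too.

For general $\Psi$ we localize with the sine and the cosine of $\frac\pi2\min\{1,\dist(X,\cB_1)/L\}$. By \eqref{ims} and \eqref{gamma}, the error is at most $CL^{-2}(\ind_{\cB_2}+Z)$. Its first part is bounded by $\frac12W$. Its second part is $o(1)N^2Z$. This gives \eqref{coercive}. Then \eqref{coercive} bounds the second part by $o(1)\hH_t$, which gives \eqref{sharp}.
\end{proof}

\subsection{Smallness of the modification}

Fix $K\ge1$ and let $\Pi=\ind(\hH_t\le KN)$ on $L^2_s(\R^{3N})$. The estimates of this section are uniform in $t\le t_*$. We call a set $\Omega\subset\R^{3N}$ \emph{negligible} if $\|\ind_\Omega\Pi\|=O(N^{-\infty})$ in operator norm. Throughout, $\Psi=\Pi\Psi$ is normalized. Then $Z[\Psi]\le CK/N$ by \eqref{coercive}. The vector $\hH_t\Psi$ lies in the range of $\Pi$ and has norm at most $KN$. So \eqref{ims} and \eqref{gamma} give
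\begin{equation}\label{weight}
\hH_t[g\Psi]\le KN\|g\Pi\|^2+\big(|\nabla g|^2+C\gamma^2Z\big)[\Psi].
\end{equation}
The weight $g$ need not be symmetric.

\begin{lemma}\label{agmon}
There is $r=r(K)>0$ such that the following set is negligible:
\[
\cN=\cB_3^2\cup\{Z\ge6N^\eta\}\cup\big(\cB_3^3\cap\{Y_r\le M-2\}\big).
\]
\end{lemma}

\begin{proof}
Let $\Omega$ be a symmetric set, and let $\sqrt{KN}\le\lambda\le c_1N$ with a small constant $c_1$. Suppose that $\hH_t\ge8\lambda^2$ on symmetric functions vanishing outside $\Omega$. Take $g=\exp(\lambda\min\{\dist(X,\Omega^c),d\})-1$. Then \eqref{weight} gives
\[
\hH_t[g\Psi]\le3\lambda^2\|g\Pi\|^2+C\lambda^2Z[g\Psi]+C\lambda^2 .
\]
For small $c_1$, \eqref{coercive} bounds the middle term by $\frac12\hH_t[g\Psi]$. Hence $4\|g\Psi\|^2\le3\|g\Pi\|^2+C$. Taking the supremum over $\Psi$ gives $\|g\Pi\|\le C$, and so
\begin{equation}\label{decay}
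\|\ind(\dist(X,\Omega^c)\ge d)\Pi\|\le Ce^{-\lambda d}.
\end{equation}

Take $\lambda=\sqrt{KN}$ and $d=\ell$. Let $\Omega$ be $\cB_4^2$ or $\cB_4^3\cap\{Y_r\le M-1\}$. On the latter set $\tilde Y_{4\ell}-Y_r\ge1$. We use Lemma \ref{free} with $\kappa=8K/c$, where $c\le1$ is the constant in \eqref{coercive}. For a small fixed $r$ and large $N$, it shows that no normalized symmetric function with kinetic energy at most $\kappa N$ vanishes outside $\Omega$. So \eqref{decay} applies, with $\lambda d\ge\ln^2N$. This proves that $\cB_3^2$ and $\cB_3^3\cap\{Y_r\le M-2\}$ are negligible.

Now let $X\notin\cB_3^2$ and $Z(X)\ge6N^\eta$. The triples with $\varrho_I\le3\ell$, together with the pairs they contain, contribute at most $4N^\eta$ to $Z$. The sets with $\varrho_I>\ell$ contribute $o(1)$. The remaining sets are mutually disjoint pairs, and they contribute at least $2N^\eta-1$. If $|X'-X|\le d:=N^{-1+\eta/2}$, then $|y_I|$ changes by more than $1$ for at most $N^\eta$ of these pairs. So $Z(X')\ge e^{-\sigma}(N^\eta-1)\ge1$. By \eqref{coercive}, we can apply \eqref{decay} with $\Omega=\{Z\ge1\}$ and with $\lambda$ a small multiple of $N$. This completes the proof.
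\end{proof}

From now on $r=r(K)$. The next lemma is the central estimate.

\begin{lemma}\label{four}
$\|\ind_{\cB_3^1}\Pi\|^2\le CN^{-17/4}$.
\end{lemma}

\begin{proof}
Fix $J$ with $|J|=4$, and set
\[
\alpha=3.4,\qquad\ell_0=N^{-1/2}/\ln N,\qquad m=\max\{\varrho_J,3L\},\qquad g=(m^{-\alpha}-\ell_0^{-\alpha})_+ .
\]
We have $|\nabla g|\le\alpha m^{-\alpha-1}\ind(\varrho_J\le\ell_0)$ and $\alpha^2<11.6$. Where $m/\ell_0$ is below a small constant, $m^{-\alpha}/g$ is close to one. Elsewhere $m^{-\alpha-1}\le C\ell_0^{-\alpha-1}$. Thus
\[
|\nabla g|^2\le11.6\,m^{-2}g^2+C\ell_0^{-2\alpha-2}\ind(\varrho_J\le\ell).
\]
Treating $|X-X'|\le L$ and $|X-X'|>L$ separately, we see that \eqref{gamma} holds with $\gamma=Cm^{-\alpha-1}\ind(\varrho_J\le\ell)+O(N^{-\infty})$. Therefore
\[
\gamma^2\le CL^{-2}g^2+C\ell_0^{-2\alpha-2}\ind(\varrho_J\le\ell)+O(N^{-\infty}).
\]
We insert these bounds into \eqref{weight}. By \eqref{coercive}, $L^{-2}Z[g\Psi]\le o(1)\hH_t[g\Psi]$. Also $KN\|g\Pi\|^2\le KN\ell_0^2\|m^{-1}g\Pi\|^2$, and $N\ell_0^2\to0$. Using \eqref{sharp} on the left, we obtain
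\begin{align*}
(12-o(1))\|m^{-1}g\Psi\|^2\le{}&(11.6+o(1))\|m^{-1}g\Pi\|^2\\
&+C\ell_0^{-2\alpha-2}\big((1+Z)\ind(\varrho_J\le\ell)\big)[\Psi]+O(N^{-\infty}).
\end{align*}
By symmetry, the last expectation equals $\binom N4^{-1}((1+Z)n_4(\ell))[\Psi]$. Since $n_4(\ell)\le n_3(\ell)^2$, Lemma \ref{agmon} bounds it by $CN^{3\eta-4}$. Taking the supremum over $\Psi$ gives $\|m^{-1}g\Pi\|^2\le C\ell_0^{-2\alpha-2}N^{3\eta-4}$.

Where $\varrho_J\le3L$ we have $m^{-1}g\ge cL^{-\alpha-1}$. Summing over $J$, we conclude that
\[
\|\ind_{\cB_3^1}\Pi\|^2\le C(L/\ell_0)^{8.8}N^{3\eta}=CN^{-4.282}(\ln N)^{8.8}.\qedhere
\]
\end{proof}

\begin{lemma}\label{small}
$\|\ind(Y_r\le M-3)(\hH_t-H_t)\Pi\|\to0$.
\end{lemma}

\begin{proof}
On $\{Y_r\le M-2\}\setminus\cN$ we have $W\le CN^{2+\eta}\ind_{\cB_3^1}$. By Lemmas \ref{agmon} and \ref{four}, the contribution of $W$ has squared norm at most $CN^{2\eta-1/4}$.

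For $U$, we use that $P_I\Psi=Q_I\Psi$ and that $Q_I$ almost commutes with $\hH_t$. Let
\[
g=\exp\big(-\sqrt N\,(Y_r-M+3)_+\big).
\]
The Lipschitz constant of $\ln g$ is bounded uniformly in $N$. Applying \eqref{ims} to $Q_I\Psi$ gives
\[
\hH_t[gQ_I\Psi]\le\|gQ_I\Psi\|\big(KN\|gQ_I\Pi\|+\|g[\hH_t,Q_I]\Pi\|\big)+C(1+Z)[gQ_I\Psi].
\]
As a function of $y_I$, the vector $Q_I\Psi$ lies in a fixed finite dimensional space of functions decaying like $e^{-4\sigma|y_I|}$. The weight $g$ differs from its value at $y_I=0$ by a factor at most $e^{C|y_I|/N}$. Equivalence of norms on that space gives $Z[gQ_I\Psi]\ge c\|gQ_I\Psi\|^2$. With \eqref{coercive}, we conclude that
\begin{equation}\label{gap}
\|gQ_I\Pi\|\le CN^{-2}\|g[\hH_t,Q_I]\Pi\| .
\end{equation}

By Lemma \ref{three}(b), $[\hH_t,Q_I]$ is the sum of two parts. The first is $\sum_{i\in I}[A_t(x_i),Q_I]$. Applied to $\Psi$, it has norm at most $C\|e^{-\sigma|y_I|}\Psi\|$. The second consists of the terms
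\begin{equation}\label{terms}
[V_N(x_{ij}),Q_I]\ \ (i\in I,\,j\notin I),\qquad\Lambda N^2[P_J,Q_I]\ \ (|J\cap I|=1,2),\qquad[W,Q_I].
\end{equation}
Up to $O(N^{-\infty})$, we may restrict the kernels of $P$ and $Q$ in these terms to $|y|,|y'|\le\ln^2N$. Then each term maps a configuration $X'$ only to configurations $X$ with $|X-X'|\le CN^{-1}\ln^2N\ll L$, and $\varrho_I\le L$ at both. For the first two kinds of terms, even $I\cup\{j\}$, respectively $I\cup J$, has size at most $L$ at both. For the third, $X$ or $X'$ lies in $\cB_2$. In every case $X'\in\cB_3$.

The configurations $X'\in\cN$ contribute $O(N^{-\infty})$. So do those with $Y_r(X')>M-2$, because of the factor $g$. We may therefore replace $\Psi$ by $\Psi'=\ind_{\cB_3^1\setminus\cN}\Psi$. Now $n_3(2\ell)<N^\eta$ at both $X$ and $X'$. Hence each configuration is an input or an output of at most $CN^\eta$ terms of the first two kinds, and each of these terms has norm at most $CN^2$.

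For the third kind, $W\le CN^{2+\eta}$ at both $X'$ and $X$. Indeed, $Z(X')<6N^\eta$, and only the terms of $Z$ which meet $I$ change. Each of those is either $O(N^{-\infty})$ or belongs to a subset of a triple counted by $n_3(2\ell)$.

By the Cauchy-Schwarz inequality, it follows that
\[
\|g[\hH_t,Q_I]\Psi\|^2\le C\|e^{-\sigma|y_I|}\Psi\|^2+CN^{4+2\eta}\|\ind(\varrho_I\le L)\Psi'\|^2+O(N^{-\infty}).
\]
The right side does not depend on $I$, by symmetry. By Lemma \ref{four}, its sum over $I$ is at most
\[
CZ[\Psi]+CN^{4+3\eta}\|\Psi'\|^2+O(N^{-\infty})\le CN^{3\eta-1/4}.
\]
So \eqref{gap} gives $\binom N3\|gQ_I\Pi\|^2\le CN^{3\eta-17/4}$.

Finally, after the same truncation and the removal of $\cN$, at most $N^\eta$ of the functions $Q_I\Psi$ are nonzero at any configuration. Thus
\[
\|gU\Psi\|^2\le CN^{4+\eta}\sum_I\|gQ_I\Psi\|^2+O(N^{-\infty})\le CN^{4\eta-1/4}.
\]
This proves the lemma, since $g=1$ where $Y_r\le M-3$.
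\end{proof}

\subsection{Proof of conditions \eqref{c2}, \eqref{c3} and \eqref{c4}}

Choose a smooth function $\vartheta$ with $\vartheta=0$ on $(-\infty,0]$ and $\vartheta=1$ on $[1,\infty)$, such that $\vartheta'=\vartheta_1^2$ with a real $\vartheta_1\in C_c^\infty(\R)$. Define
\[
G=1-\vartheta(Y_r-M+4).
\]
Thus $G=1$ for $Y_r\le M-4$, and $G=0$ for $Y_r\ge M-3$.

\begin{lemma}\label{static}
If $\Phi=\Pi\Phi$ and $\|\Phi\|\le1$, then $G\Phi$ satisfies \eqref{c2}, \eqref{c3} and \eqref{c4}, uniformly in $\Phi$ and $t$.
\end{lemma}

\begin{proof}
Condition \eqref{c2} follows from \eqref{coercive}. Lemmas \ref{agmon} and \ref{four} give $\|\ind_{\cB_3}G\Phi\|^2\le CN^{-17/4}$. This implies \eqref{c4}, because $(4/3)^3<3$.

Let $f=\min\{1,\dist(X,\cB_1)/L\}$. Then $\|(1-f)G\Phi\|^2\le CN^{-17/4}$ and $T[fG\Phi]\le CN+CL^{-2}N^{-17/4}\le CN$. Lemma \ref{hardy}, applied to the symmetric function $fG\Phi$, gives $N^4\|\ind(|x_{12}|\le b/N)fG\Phi\|^2\le C_bN$. This proves \eqref{c3}.
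\end{proof}

\subsection{Proof of condition \eqref{c1}}

Let $\cH_t=\hH_t/N\ge1$, acting on $L_s^2$. Its derivative is $\dot\cH_t=N^{-1}\sum_j\dot A_t(x_j)$. We first show that $\cH_t$ asymptotically commutes with $\dot\cH_t$ and with $Y_r$.

\begin{lemma}\label{comm}
Let $\chi$ and $f$ be smooth functions with compactly supported derivatives, $f$ real. Let $B$ be $\dot\cH_t$ or $f(Y_r)$. Then
\[
\|[B,\chi(\cH_t)]\|\to0,\qquad\|\partial_t\chi(\cH_t)-\dot\cH_t\chi'(\cH_t)\|\to0 .
\]
Moreover, for $\Phi=\Pi\Phi$ with $\|\Phi\|\le1$,
\begin{equation}\label{lockin}
\langle\Phi,[U,f(Y_r)]\Phi\rangle\to0,\qquad N^{-1}T[f(Y_r)\Phi]\le CK\|f(Y_r)\Phi\|^2+o(1).
\end{equation}
All limits are uniform in $t$, in $\Phi$, and under bounded translations of $\chi$ and $f$.
\end{lemma}

\begin{proof}
Let $B$ be a bounded symmetric function with $|\nabla_jB|\le C/N$ and $|\Delta B|\le C$. Then $\|[T,B]\cH_t^{-1/2}\|\le C$. If only $y_I$ is changed, $B$ changes by at most $CN^{-2}|y_I-y_I'|$. So
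\[
|\langle\Phi',[U,B]\Phi\rangle|\le CZ[\Phi']^{1/2}Z[\Phi]^{1/2}
\]
for all $\Phi,\Phi'$. As $Z\le C\cH_t/N$, this gives the first part of \eqref{lockin} and
\begin{equation}\label{formcomm}
\|\cH_t^{-1/2}[\cH_t,B]\cH_t^{-1/2}\|\le C/N .
\end{equation}
In particular $\|[B,\mathsf R]\|\to0$ for $\mathsf R=\cH_t^{-1}$. This covers $B=f(Y_r)$ and $B=B_\delta:=N^{-1}\sum_j(w_\delta*\dot A_t)(x_j)$.

Let $D=\dot A_t-w_\delta*\dot A_t$. For $\rho\in W^{1,1}(\R^3)$ we have $|\int D\rho|\le C\delta\|\nabla\rho\|_1$. Hence, for every symmetric $\Phi$,
\[
\|(\dot\cH_t-B_\delta)\Phi\|^2\le\frac CN\|\Phi\|^2+\big|\big(D(x_1)D(x_2)\big)[\Phi]\big|\le C(N^{-1}+\delta)\cH_t[\Phi].
\]
Letting $N\to\infty$ and then $\delta\to0$ shows $\|[\dot\cH_t,\mathsf R]\|\to0$.

Write $\chi(\cH_t)=\tilde\chi(\mathsf R)$ with $\tilde\chi\in C_c^\infty(\R)$. We have $\dot{\mathsf R}=-\mathsf R\dot\cH_t\mathsf R$, and Duhamel's formula gives
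\[
\|[B,e^{\im s\mathsf R}]\|\le|s|\,\|[B,\mathsf R]\|,\qquad\|\partial_te^{\im s\mathsf R}-\im s\dot{\mathsf R}e^{\im s\mathsf R}\|\le s^2\|[\dot{\mathsf R},\mathsf R]\| .
\]
The two operator limits follow by Fourier inversion.

Finally choose $0\le\chi\le2K$ with $\chi(s)=s$ on $[1,K]$, and let $B=f(Y_r)$. By \eqref{formcomm} and the first limit,
\[
\cH_t[B\Phi]=\langle B\Phi,B\chi(\cH_t)\Phi\rangle+o(1)=\chi(\cH_t)[B\Phi]+o(1).
\]
With \eqref{coercive}, this gives the second part of \eqref{lockin}.
\end{proof}

\begin{lemma}\label{cutdyn}
Fix $K_0\ge1$. Let $\Phi_0=\ind(\cH_0\le K_0)\Phi_0$ be normalized and condense in $\phi_0$. Then the solution of \eqref{schroe} with initial datum $\Phi_0$ condenses in $\phi_t$, uniformly on $[0,t_*]$.
\end{lemma}

\begin{proof}
\emph{Step 1: the energy cutoff persists.} Let $\im\partial_t\widehat\Psi_t=\hH_t\widehat\Psi_t$ with $\widehat\Psi_0=\Phi_0$, and let $v_0=\|\dot A\|_\infty$. Evaluate $\vartheta$ and $\vartheta_1$ at $\cH_t-K_0-v_0t$. Lemma \ref{comm} gives
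\[
\frac d{dt}\langle\widehat\Psi_t,\vartheta\,\widehat\Psi_t\rangle=(\dot\cH_t-v_0)[\vartheta_1\widehat\Psi_t]+o(1)\le o(1).
\]
Put $K=K_0+v_0t_*+2$ and $r=r(K)$. We have shown that $\|\ind(\cH_t\ge K-1)\widehat\Psi_t\|\to0$. The vector $\Phi_t=(1-\vartheta(\cH_t-K+1))\widehat\Psi_t$ lies in the range of $\Pi$. By Lemma \ref{comm} again, uniformly on $[0,t_*]$,
\begin{equation}\label{approx}
\|\Phi_t-\widehat\Psi_t\|\to0,\qquad\|(\im\partial_t-\hH_t)\Phi_t\|\to0 .
\end{equation}

\emph{Step 2: $Y_r$ moves with finite speed.} Suppose that $\Phi_{t_0}$ condenses in $\phi_{t_0}$. Now evaluate $\vartheta$ and $\vartheta_1$ at $Y_r-M+7-v(t-t_0)$. By \eqref{approx} and \eqref{lockin},
\begin{align*}
\frac d{dt}\langle\Phi_t,\vartheta\,\Phi_t\rangle&=-v\|\vartheta_1\Phi_t\|^2+2\operatorname{Im}\langle\vartheta_1\Phi_t,\nabla Y_r\cdot\nabla(\vartheta_1\Phi_t)\rangle+o(1)\\
&\le(C_r\sqrt K-v)\|\vartheta_1\Phi_t\|^2+o(1).
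\end{align*}
Choose $v=C_r\sqrt K$, which does not depend on $t_0$, and let $t_1=\min\{t_0+1/v,t_*\}$. By \eqref{lln}, the expectation tends to zero at $t=t_0$. Hence, uniformly on $[t_0,t_1]$,
\begin{equation}\label{inside}
\|\ind(Y_r\ge M-5)\Phi_t\|\to0 .
\end{equation}

\emph{Step 3: removing the modification.} By \eqref{inside}, $\|(1-G)\Phi_t\|\to0$. We have
\[
(\im\partial_t-H_t)G\Phi_t=G(\im\partial_t-\hH_t)\Phi_t+G(\hH_t-H_t)\Phi_t-[T,G]\Phi_t .
\]
The first two terms tend to zero by \eqref{approx} and Lemma \ref{small}. The function $f=\vartheta(Y_r-M+5)$ equals one wherever $G\neq1$. So, by \eqref{lockin} and \eqref{inside},
\[
\|[T,G]\Phi_t\|\le C\|f\Phi_t\|+CN^{-1/2}T[f\Phi_t]^{1/2}\to0 .
\]
Thus $G\Phi_t$ satisfies \eqref{c1} on $[t_0,t_1]$. By Lemmas \ref{static} and \ref{criterion}, $\Phi_t$ condenses in $\phi_t$ uniformly on this interval. By Duhamel's formula, $\Phi_t$ differs there by $o(1)$ from the solution of \eqref{schroe} which equals $\Phi_{t_0}$ at time $t_0$.

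Starting from $t_0=0$, finitely many repetitions of Steps 2 and 3 cover $[0,t_*]$.
\end{proof}

It remains to approximate the initial data of Theorem \ref{theo}.

\begin{lemma}\label{data}
For every $\delta>0$ there are $K_0$ and a sequence $\Phi_0$ as in Lemma \ref{cutdyn} such that $\limsup_N\|\Phi_0-\Psi_0\|\le\delta$.
\end{lemma}

\begin{proof}
\emph{Step 1.} We show that
\begin{equation}\label{tight}
\varepsilon(K):=\limsup_N\|\ind(\cH_0>K)\Psi_0\|\to0\qquad\text{as }K\to\infty .
\end{equation}
Let $\Psi'=\ind(T\le\kappa N)\Psi_0$, so that $\|\Psi'-\Psi_0\|^2\le C/\kappa$. The function
\[
f=\min\big\{1,\ \dist(X,\cB_2^1)/L,\ \dist(X,\cB_2^2\cup\cB_2^3)/\ell\big\}
\]
equals one outside $\cB_3$. By \eqref{triples}, $\|\ind_{\cB_3^1}\Psi'\|^2\le C_\kappa N^3L^5\le C_\kappa/N$. By Lemma \ref{free} and \eqref{lln}, $\|\ind_{\cB_4^2\cup\cB_4^3}\Psi_0\|\to0$. Hence $\limsup_N\|f\Psi'-\Psi_0\|^2\le C/\kappa$, and
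\[
T[f\Psi']\le2\kappa N+2\ell^{-2}+C_\kappa L^{-2}N^{-1}\le C_\kappa N .
\]
Since $f\Psi'$ vanishes on $\cB_2$, the penalty $W$ does not act on it. Lemma \ref{hardy} then gives $\cH_0[f\Psi']\le C_\kappa$. Letting first $K$ and then $\kappa$ tend to infinity proves \eqref{tight}.

\emph{Step 2.} We show that $e^{-\im s\cH_0}\Psi_0$ condenses in $\phi_0$ for each fixed $s\in\R$. Fix $\chi\in C_c^\infty(-1,1)$ with $0\le\chi\le1$ and $\chi=1$ on $[0,\frac12]$. For $K\ge1$, with $r=r(K)$ and $G$ as above, let
\[
\Xi_s=G\,e^{-\im s\cH_0}\chi(\cH_0/K)\Psi_0 .
\]
By Lemma \ref{comm}, $G$ can be moved to the right up to $o(1)$. By \eqref{lln}, $\|(1-G)\Psi_0\|\to0$. Thus $\limsup_N\|\Xi_s-e^{-\im s\cH_0}\Psi_0\|\le\varepsilon(K/2)$.

Lemma \ref{small} and $\|[T,G]\Pi\|\le C$ give $\|(\im\partial_s-N^{-1}H_0)\Xi_s\|\le C/N$. By Lemma \ref{static}, the bound \eqref{lip} holds for $\Xi_s$. So $\partial_s\|p_1^\xi\Xi_s\|^2=O(1/N)$ for every normalized $\xi\in C_c^\infty(\R^3)$. Letting $N\to\infty$, then $K\to\infty$, and then $\xi\to\phi_0$ in $L^2$ proves the claim.

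\emph{Step 3.} By Fourier inversion and dominated convergence, $\chi(\cH_0/K_0)\Psi_0$ condenses in $\phi_0$ for every $K_0$. By \eqref{tight}, its normalization has the required properties for large $K_0$.
\end{proof}

\end{document}
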